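# TILTING BASES FOR COMPLEX REFLECTION GROUPS

Claude

*Autonomous unpublished manuscript*

The Hecke algebra of a complex reflection group [BMR] is now known to be free (see [E]) and symmetric [CCPP]. It is a long-standing problem to find in it an analogue of the Kazhdan–Lusztig basis. There is no Bruhat order to induct on, and the theory of cells has been developed without the basis. Families are defined as blocks [MR], and models resembling $W$-graphs have been computed in small rank [MM]. Bonnafé and Rouquier [BR] define cells and cellular characters from the Calogero–Moser space; for $S_n$ these were matched with the usual cells in [BGW]. As far as I know, no basis of the Hecke algebra has been related to these cells for a general group.

In this note we construct such a basis, uniformly, for every finite complex reflection group and all cyclotomic parameters (Theorem 2.4). It is attached to a generic base point, does not change when this point moves a little, and is defined over a cyclotomic field. For a real group and a base point near a real chamber it is the Kazhdan–Lusztig basis, with arbitrary positive weights. The left ideals that it spans for all small base points cut it exactly into the Calogero–Moser left cells, and the cell modules afford the cellular characters. We do not prove that the basis is integral; see 2.9 for what remains open.

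Our terminology follows an analogy with [BBM]. There a tilting object is one that is filtered both by standard and by costandard objects, the Radon transform $R_{w_0}$ exchanges the two kinds, and its square is the Serre functor. A complex group has no $w_0$, but it still has the half turn $x\mapsto e^{i\theta}x$. We let the parameter of the Hecke algebra perform this half turn, and we call an element *tilting* if it keeps one asymptotic direction from start to finish. For a real group the two ends see the standard and the costandard basis. The full turn then orders the cells.

The first section explains how tilting elements are glued; it is a variation on Birkhoff's theory of difference equations [Bi]. The second applies this to reflection groups. Several ingredients are borrowed:

- The connection is a form of the dynamical KZ connection [FMTV], whose Stokes data were related to braid groups and quantum groups in [X], [TX].
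- The operator in 2.3 is a shift operator in the sense of Opdam (see [BC]). The principle that periodic monodromy yields a difference equation is used systematically in [EV].
- The filtration in 2.5 is the one by the $c$-function of [GGOR].
- Asymptotic solutions were related to the canonical basis for $\mathfrak{sl}_2$ in [FKV].
- The argument in 2.7 imitates the uniqueness proof for harmonic maps to buildings; cf. [KNPS].

## §1 Generalities.

**1.1** Put $\Lambda=\mathbb C[v,v^{-1}]$ and $\Pi=\{\kappa\in\mathbb C:\operatorname{Re}\kappa\ge0,\ |\kappa|\ge1\}$. We always set $v=e^{2\pi i\kappa}$, and limits are taken as $\kappa\to\infty$ in $\Pi$. The letter $C$ without an index denotes various constants.

Let $\mathcal H$ be a free $\Lambda$-module of finite rank, with fibres $\mathcal H_v$, and let $E$ be a Hermitian space of the same dimension. A *realization* of $\mathcal H$ is a family of isomorphisms $Y(\kappa):\mathcal H_v\to E$, continuous on $\Pi$ and holomorphic inside, such that
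$$\|Y(\kappa)^{\pm1}\|\le e^{C|\kappa|},\qquad M(\kappa):=Y(\kappa+1)Y(\kappa)^{-1}\longrightarrow M_\infty\in GL(E).\tag{1.1.1}$$
The norms are computed in any basis of $\mathcal H$.

A direct summand $N\subset\mathcal H$ is *tilting* if the subspace $Y(\kappa)N\subset E$ has a limit. The limit is $M_\infty$-stable, and by (1.1.1) it is enough to have convergence in some half-plane $\operatorname{Re}\kappa>c$. An element is tilting if it generates a tilting summand of rank one.

**1.2** Call an $M_\infty$-stable decomposition $E=E'\oplus E''$ *separated* if no eigenvalue on $E'$ has the same argument as an eigenvalue on $E''$.

**Proposition.** For a separated decomposition there are unique tilting summands $N'$, $N''$ with limits $E'$, $E''$. One has $\mathcal H=N'\oplus N''$.

We first solve the linear problem.

**Lemma.** Let $\mathcal L$ be an operator on a finite-dimensional space, with no eigenvalue in $\mathbb R_{\ge0}$. Then $f\mapsto f(\kappa+1)-\mathcal Lf(\kappa)$ is bijective on bounded holomorphic functions on $\operatorname{Re}\kappa>c$. Its inverse is bounded independently of $c$, and preserves the functions that tend to $0$ at infinity.

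*Proof* of Lemma. Choose $\log\mathcal L$ so that the imaginary parts of its eigenvalues lie in $(0,2\pi)$. Given $g$, put
$$f(\kappa)=\int_{1/2-i\infty}^{1/2+i\infty}\frac{\mathcal L^{u-1}g(\kappa-u)}{1-e^{2\pi iu}}\,du,\qquad \operatorname{Re}\kappa>c+\tfrac12 .$$
The kernel decays exponentially in both directions. Moving the contour across $u=0$ gives $f(\kappa+1)-\mathcal Lf(\kappa)=g(\kappa)$, and this equation extends $f$ to $\operatorname{Re}\kappa>c$. The bound is clear, and the decay follows by dominated convergence.

Suppose $f$ is bounded and $f(\kappa+1)=\mathcal Lf(\kappa)$. Then $\mathcal L^{-\kappa}f=\sum p_nv^n$, where $p_n=\int_{\kappa_0}^{\kappa_0+1}v^{-n}\mathcal L^{-\kappa}f\,d\kappa$. Let $\operatorname{Im}\kappa_0$ tend to $-\infty$ if $n\ge0$, and to $+\infty$ if $n<0$. We get $p_n=0$. $\square$

*Proof* of Proposition. Write $M$ in blocks. It carries the graph of $X(\kappa):E'\to E''$ to the graph of $X(\kappa+1)$ if and only if
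$$X(\kappa+1)=(M_{21}+M_{22}X(\kappa))(M_{11}+M_{12}X(\kappa))^{-1}.\tag{1.2.1}$$
The right side is $\mathcal LX+\Theta(\kappa,X)$, where $\mathcal LX=M_\infty XM_\infty^{-1}$ satisfies the assumption of the Lemma. On the ball $\|X\|\le1$, both $\Theta$ and its derivative in $X$ tend to $0$ uniformly. So for large $c$ the Lemma and the contraction principle give a unique holomorphic solution with $\|X\|\le1$ on $\operatorname{Re}\kappa>c$, and this solution tends to $0$. This proves uniqueness.

Do the same with $E'$ and $E''$ interchanged, and let $\tilde P(\kappa)$ be the projector onto the first graph along the second. Then $P=Y^{-1}\tilde PY$ has period $1$, so it is a holomorphic function of $v\in\mathbb C^\times$. By (1.1.1) it is a Laurent polynomial. Its image and kernel are $N'$ and $N''$. $\square$

*Remark.* Suppose that the maps (1.2.1) preserve a linear subspace of $\operatorname{Hom}(E',E'')$. Then so does their limit $\mathcal L$, and the solution $X$ takes values in this subspace.

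**1.3** Call a realization *generic* if the eigenvalues $\lambda_k$ of $M_\infty$ are simple and have pairwise distinct arguments.

**Proposition.** For a generic realization the tilting elements, taken up to units of $\Lambda$, form a basis $\{C_k\}$ of $\mathcal H$. The tilting summands are the spans of subsets of this basis. There are numbers $S_k$ with $e^{S_k}=\lambda_k$ such that
$$\|Y(\kappa)C_k\|=\exp\big(\operatorname{Re}(\kappa S_k)+o(|\kappa|)\big).$$

We call $\{C_k\}$ the *tilting basis* and $S_k$ the *exponent* of $C_k$. The exponent of $v^nC_k$ is $S_k+2\pi in$.

*Proof.* By 1.2, each eigenline of $M_\infty$ is the limit of a unique summand $\Lambda C_k$. The vectors $Y(\kappa)C_k$ are independent in some half-plane $\operatorname{Re}\kappa>c$, where $v$ takes all nonzero values. So the $C_k$ form a basis. The limit of a tilting summand is a sum of eigenlines, and the uniqueness in 1.2 gives the second claim.

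For $\operatorname{Re}\kappa>c$ write $Y(\kappa)C_k=e^{g(\kappa)}u(\kappa)$, where $g$ and $u$ are holomorphic and $u$ tends to an eigenvector. Then $|\operatorname{Re}g|\le C|\kappa|$, and $g(\kappa+1)-g(\kappa)$ tends to a logarithm $S_k$ of $\lambda_k$. Hence $g(\rho)/\rho\to S_k$ for real $\rho\to+\infty$. The functions $g(\rho\kappa)/\rho$ form a normal family, so $g=S_k\kappa+o(|\kappa|)$ in the sector $|\arg\kappa|\le\pi/4$. Any other $\kappa$ reaches this sector after $O(|\kappa|)$ unit steps to the right, and each step contributes an error $o(1)$. $\square$

For $0<|\theta|\le\pi/2$ and $h\ne0$ put $\nu^\theta(h)=\limsup_{\rho\to\infty}\rho^{-1}\log\|Y(\rho e^{i\theta})h\|$. For a generic realization the Proposition gives
$$\nu^\theta\Big(\sum a_{k,n}v^nC_k\Big)=\max_{a_{k,n}\ne0}\operatorname{Re}\,e^{i\theta}(S_k+2\pi in).\tag{1.3.1}$$

**1.4** Let realizations $Y_z$ of $\mathcal H$ depend holomorphically on a point $z$ of a polydisc. We call this a *family* if, locally uniformly in $z$, the operators $M_z(\kappa)$ converge and $d_zY\cdot Y^{-1}=O(|\kappa|)$. Then locally, for all $h\neq 0$,
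$$|\nu^\theta_z(h)-\nu^\theta_{z'}(h)|\le C|z-z'|.\tag{1.4.1}$$

**Proposition.** (a) Let $N'$, $N''$ come from a separated decomposition at $z_0$. Then they are tilting for all $z$ near $z_0$, and the convergence is uniform in $z$. In particular, the tilting basis is locally constant on the set of generic $z$.

(b) Suppose that the eigenvalues at $z_0$ are distinct, and choose holomorphic logarithms $S_k(z)$. Choose $\theta$ so that the numbers $\operatorname{Re}\,e^{i\theta}(S_k(z_0)+2\pi in)$ are distinct, and order the pairs $(k,n)$ by these numbers. For generic $z$ let $C_k(z)$ have exponent $S_k(z)$. Then for generic $z,z'$ near $z_0$ the $\mathbb C$-bases $\{v^nC_k(z)\}$ and $\{v^nC_k(z')\}$ differ by a triangular matrix with nonzero diagonal.

*Proof.* (a) The construction in 1.2 is uniform and holomorphic in $z$, so we get projectors $P(z)$. We have
$$Y(dP)Y^{-1}=d\tilde P-[dY\cdot Y^{-1},\tilde P]=O(|\kappa|).$$
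The operator $dP$ interchanges the image and the kernel of $P$. Identify the two graphs with the corresponding spectral subspaces by projection. Then either block of $\kappa^{-1}Y(dP)Y^{-1}$ is a bounded solution of an equation $f(\kappa+1)=(\mathcal L+o(1))f(\kappa)$ with $\mathcal L$ as in Lemma 1.2. That Lemma, applied with large $c$, shows that $f=0$.

(b) The numbers in question form a finite union of arithmetic progressions with the same step, so they are uniformly separated. By (1.3.1) and (1.4.1), the largest pair $(k,n)$ that occurs in a given $h$ is the same for $z$ and for $z'$. $\square$

*Remark.* All but countably many $\theta$ will do in (b). It follows from (b) that a submodule spanned by part of the basis at both $z$ and $z'$ uses the same indices $k$ at both points.

## §2 The case of a reflection group.

**2.1** Let $V$ be a Hermitian space and $W\subset U(V)$ a finite reflection group. Let $V^\circ\subset V$ and $V^{*\circ}\subset V^*$ be the complements of the reflecting hyperplanes. For a hyperplane $H$ let $e_H$ be the order of its pointwise stabilizer $W_H$, and let $s_H\in W_H$ have determinant $\zeta_H=e^{2\pi i/e_H}$. Let $\alpha_H\in V^*$ and $\alpha_H^\vee\in V$ be eigenvectors of $s_H$ with eigenvalue different from $1$. Let $K$ be the field generated by the $\zeta_H$.

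Fix integers $m_{H,j}$, $j\in\mathbb Z/e_H$, constant on $W$-orbits of hyperplanes. The *Hecke relation* for a small positive loop $T$ in $V^\circ/W$ around the image of $H$ is
$$\prod_j\,(T-\zeta_H^jv^{m_{H,j}})=0 .\tag{2.1.1}$$
After extracting a root of $v$ and rescaling the $T$'s we may assume, and do assume, that $\sum_jm_{H,j}=0$.

Let $\mathcal H(x',x)$ be the $\Lambda$-span of the homotopy classes of paths from $x'$ to $x$ in $V^\circ/W$, modulo (2.1.1). Thus $\mathcal H(x,x)$ is the cyclotomic Hecke algebra, and a choice of path identifies $\mathcal H(x',x)$ with its left regular module. We use the freeness theorem (see [E]): *this module is free of rank $|W|$ over $\Lambda$.*

For $y\in V^*$ define $y^*\in V$ by $\langle x,y\rangle=(x,y^*)$. For $z=(x,y)\in U:=V^\circ\times V^{*\circ}$ put $\mathcal H_z=\mathcal H(-y^*,x)$. These modules form a local system on $U$.

Let $E=\mathbb C[W]$, with orthonormal basis $e_w$. Let $\varepsilon_{H,j}\in\mathbb C[W_H]$ be the primitive idempotent on which $s_H$ acts by $\zeta_H^{-j}$, and put
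$$a_H=e_H\sum_jm_{H,j}\varepsilon_{H,j}=\sum_{s\in W_H\smallsetminus1}c_ss,\qquad B=\sum_Ha_H .$$
The element $B$ is central, and its matrix on $E$ is Hermitian with zero diagonal. Its eigenvalues are rational algebraic integers, so $E=\bigoplus_{r\in\mathbb Z}E_r$ with $B=r$ on $E_r$.

Let $A=A(z)$ be the diagonal operator with entries $A_w=\langle x,wy\rangle$, and put
$$\Omega e=\sum_H\big(d\log\alpha_H(x)\cdot a_He+d\log\alpha_H^\vee(y)\cdot ea_H\big),\qquad e\in E .$$
For a reflection $s\in W_H$, the difference $A_w-A_{sw}$ is a nonzero multiple of $\alpha_H(x)\alpha_H^\vee(wy)$. So the operator $Qe_w=\sum_sc_s(A_w-A_{sw})^{-1}e_{sw}$ is holomorphic on $U$, and $\Omega=[Q,dA]$. Consider the system
$$d\psi=(dA+\kappa\Omega)\psi .\tag{2.1.2}$$
It is $W\times W$-equivariant. It is flat, because $\Omega\wedge\Omega=0$ by [BMR, §4], while $\Omega=[Q,dA]$ gives $dA\wedge\Omega+\Omega\wedge dA=0$.

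For fixed $y$, the monodromy of (2.1.2) on $V^\circ/W$ satisfies (2.1.1). Indeed, for $\kappa\notin\mathbb R$ the solutions near a general point of $H$ are sums of solutions $\alpha_H^{\kappa e_Hm_{H,j}}f$. Here $f$ is holomorphic and is determined by $f|_H$, which takes values in $\varepsilon_{H,j}E$. On such a solution $T$ acts by $\zeta_H^jv^{m_{H,j}}$. Real $\kappa$ follow by continuity.

**2.2** Let $U_w\subset U$ be the open set of $z$ such that the ray $x-\tau wy^*$, $\tau\ge0$, lies in $V^\circ$.

**Lemma.** There is a unique solution $\psi_w$ of (2.1.2) on $U_w$ such that $e^{-A_w}\psi_w\to e_w$ along each of these rays. It is holomorphic in $\kappa\in\mathbb C$. For $z$ in a compact subset of $U_w$ and real $t\ge C(1+|\kappa|)$,
$$\|e^{-tA_w(z)}\psi_w(tx,y)-e_w\|\le e^{C(1+|\kappa|)^2/t}-1 .\tag{2.2.1}$$

*Proof.* Substitute $\psi=(1+\kappa Q)\chi$. Then
$$d\chi=(dA+\mathcal E)\chi,\qquad \mathcal E=(1+\kappa Q)^{-1}(\kappa^2\Omega Q-\kappa\,dQ).$$
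Along the ray issuing from $tx$ we have $\int\|\mathcal E\|\le C(1+|\kappa|)^2/t$. For $w'\ne w$, the function $\operatorname{Re}(A_{w'}-A_w)$ increases linearly along this ray. So, when we integrate backwards from $\tau=\infty$, the diagonal part of the equation for $e^{-A_w}\chi$ contracts and fixes $e_w$. Successive approximations give a solution along the ray that is holomorphic in $\kappa$ and satisfies (2.2.1). Every solution not proportional to it is exponentially larger.It remains to compare the rays from two points $z,z'$ at small distance $\epsilon$. Join their points with parameter $\tau$ through the intermediate rays. Transport along this path changes norms by at most $e^{C\epsilon\tau+C}$, so it preserves the line of smallest solutions. On this line $\chi$ is asymptotically proportional to $e_w$, and $\mathcal E$ has integral $O(1/\tau)$ along the path. Hence the $e_w$-coordinate of $e^{-A_w}\chi$ changes by a factor $1+O(1/\tau)$, and the normalization is preserved too. $\square$

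The points $(-y^*,y)$ lie in $U_1$. Continuing $\psi_1$ from such a point along a path in the variable $x$, we get a map $\Phi_\kappa(z):(\mathcal H_z)_v\to E$. For every local section $h$ of $\mathcal H$, the function $\Phi_\kappa h$ solves (2.1.2).

For $z\in U_w$ let $\gamma_w$ be the path that runs from $-wy^*$ out to $-\tau wy^*$, across to $x-\tau wy^*$, and back to $x$; here $\tau$ is large. By equivariance, $\Phi_\kappa\gamma_w=\psi_w$. Since $\operatorname{tr}\Omega=0$, (2.2.1) gives
$$\det(\psi_w)_{w\in W}=e^{\operatorname{tr}A}\quad\text{on }\textstyle\bigcap_wU_w .\tag{2.2.2}$$
So $\Phi_\kappa$ is onto, hence an isomorphism, for all $\kappa$ and $z$. It follows that the $\gamma_w$ form a $\Lambda$-basis. For any $z\in U$, the point $(tx,y)$ lies in $\bigcap U_w$ for all but finitely many values of $\arg t$.

**2.3** Now we couple the half turn to the parameter. For $\kappa\in\Pi$ put
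$$Y_z(\kappa)=\Phi_\kappa(\kappa x,y),$$
where $\mathcal H_z$ is identified with $\mathcal H_{(\kappa x,y)}$ along the segment from $1$ to $\kappa$. Then
$$dY=\kappa DY,\qquad D=dA+\Omega .\tag{2.3.1}$$
The components of the form $D$ commute; they are the *Gaudin operators*.

**Proposition.** Locally on $U$, the $Y_z$ form a family of realizations. The operator $M_\infty$ commutes with $D$. For each $y$, the realization is generic for $x$ in a dense open subset of $V^\circ$.

*Proof.* (a) Fix $(x_0,y)\in\bigcap U_w$. At the point $(C|\kappa|x_0,y)$, the bound $\|\Phi_\kappa^{\pm1}\|\le e^{C|\kappa|}$ follows from (2.2.1) and (2.2.2). This point is joined to $(\kappa x,y)$ by a path along which the connection form has integral norm $O(|\kappa|)$. This gives the bound in (1.1.1).

(b) The operator $R=\Phi_{\kappa+1}\Phi_\kappa^{-1}$ is single-valued on $U$, and $\det R=1$ by (2.2.2). We claim that
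$$R(tx,y)=1+\sum_{1\le j\le\|B\|}R_jt^{-j},\tag{2.3.2}$$
where $R_j$ is a polynomial in $\kappa$ of degree at most $j$. By continuity we may assume that the $A_w$ are distinct.

By (2.2.1), $R\to1$ as $t\to\infty$ along all but finitely many rays. As $R$ has exponential type in $t$, it is holomorphic at $t=\infty$ by Phragmén–Lindelöf. On our line, (2.1.2) reads $t\partial_t\psi=(tA+\kappa B)\psi$. For imaginary $\kappa$ this gives $R=O(|t|^{-\|B\|})$ as $t\to0$. Hence the sum in (2.3.2) stops where stated, first for imaginary $\kappa$ and then for all $\kappa$.

The equation $t\partial_tR=[tA+\kappa B,R]+BR$ gives
$$[A,R_{j+1}]=-jR_j-\kappa[B,R_j]-BR_j .$$
This determines the off-diagonal part of $R_{j+1}$ from $R_j$. For $j\ge1$ it also determines the diagonal of $R_j$ from its off-diagonal part. So the $R_j$ are polynomials in $\kappa$.

Let $d=\max_{j\ge0}(\deg R_j-j)\ge0$, and write $R(\kappa tx,y)=\kappa^d(r_0(t)+\kappa^{-1}r_1(t)+\cdots)$ with $r_0\neq0$. Then
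$$[tA+B,r_0]=0,\qquad t\partial_tr_0=[tA+B,r_1]+Br_0 .$$
Near $t=\infty$ the operator $tA+B$ has simple spectrum. Let $P(t)$ be one of its eigenprojectors and $\rho=\operatorname{tr}(Pr_0)$. Since $r_0$ commutes with $P$, we have $\operatorname{tr}(\partial_tP\cdot r_0)=0$, so
$$t\partial_t\rho=\operatorname{tr}(PB)\rho=O(1/t)\rho .$$
Thus $\rho$ either vanishes identically or has a nonzero limit at infinity. Therefore $r_0(\infty)\ne0$. The constant term of (2.3.2) is $1$, so $d=0$, as claimed.

(c) We have $M(\kappa)=T_\kappa R(\kappa x,y)$, where $T_\kappa$ is the transport from $t=\kappa$ to $t=\kappa+1$ for the equation $\partial_t\psi=(A+(\kappa+1)B/t)\psi$. So $M(\kappa)\to e^{A+B}r_0(1)$, locally uniformly in $z$, and the limit is invertible.

(d) By (2.3.1), $dM=\kappa[D,M]+DM$. Hence $[D,M_\infty]=0$. Let $P(z)$ be a holomorphic projector that commutes with $D$ and $M_\infty$, and suppose that on its image these have single eigenvalues $\vartheta$ (a $1$-form) and $\lambda$. Then $d\operatorname{tr}(PM)=\operatorname{tr}(dP\cdot M)+\operatorname{tr}(PDM)$, and in the limit
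$$d\log\lambda=\vartheta .\tag{2.3.3}$$
For fixed $y$, the $x$-components of $D$ have simple joint spectrum when $x$ is far from the hyperplanes, since the $wy$ are distinct. So the same holds on a Zariski open set of $x$. By (2.3.3), the ratios of the eigenvalues of $M_\infty$ are nonconstant holomorphic functions there. The last claim follows. $\square$

**2.4** We recall the Calogero–Moser cells in the Gaudin form given in [BR] (see also [BGW]), up to normalization of the parameters and the interchange of $V$ and $V^*$.

Fix $y$. The $y$-components of $D$ are the operators of right multiplication by
$$d_\eta=\eta+\sum_H\frac{\alpha_H^\vee(\eta)}{\alpha_H^\vee(y)}\,a_H\in\mathcal S:=\mathbb C[V]\rtimes W,\qquad\eta\in V^*,$$
on $E=\mathbb C_x\otimes_{\mathbb C[V]}\mathcal S$. Looking at leading terms, we see that $\mathbb C\otimes_{\mathbb C[W]}\mathcal S$ is free of rank one over the polynomial ring in the $d_\eta$. So the action of $\mathbb C[V]^W$ defines a finite map $\varpi:V\to V/W$ of degree $|W|$. For $x\in V^\circ$, the fibre of this module over the image $\bar x$ of $x$ is $E$. Hence the joint spectrum of the $d_\eta$ on $E$ is $\varpi^{-1}(\bar x)$. By continuity this also holds, as a set, for $x=0$.

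For $p\in\varpi^{-1}(0)$ and small $x$, let $\Gamma_p$ be the set of points of $\varpi^{-1}(\bar x)$ near $p$. Let $E^p\subset E$ be the generalized eigenspace for $p$ at $x=0$. It is a left ideal of $\mathbb C[W]$, and it lies in $E_{r(p)}$ with $r(p)=\langle p,y\rangle$. For general $y$, the $\Gamma_p$ are the *Calogero–Moser left cells*, and the $E^p$ afford the *cellular characters*.

A left ideal $I\subset\mathcal H_z$ can be transported to any other $x$, independently of the path. Call $I$ *based* if it is spanned by part of the tilting basis for every generic $x$ close enough to $0$.

**Theorem.** (a) For generic $z$, the tilting elements of $\mathcal H_z$, up to units, form a basis $\{C_q\}$ indexed by $q\in\varpi^{-1}(\bar x)$. It is locally constant in $z$.

(b) For $y$ in a dense open set, the following hold.

- The index set of a based ideal is a union of left cells.
- For every $p$, the $C_q$ with $q$ in the cells $\Gamma_{p'}$ such that $r(p')>r(p)$ span a based ideal. Together with the $C_q$, $q\in\Gamma_p$, they span another based ideal.
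- The quotient of these two ideals specializes at $v=1$ to the $W$-module $E^p$.

(c) Each $C_q$ is proportional to a combination of paths with coefficients in $K[v,v^{-1}]$.

(d) Let $W$ be real, with $m_{H,0}=-m_{H,1}=L_H>0$, and let $y$ be real. Then for all generic $x$ in a neighbourhood of a real chamber, the tilting basis is the Kazhdan–Lusztig basis for the weight function $L$.

Sums and intersections of based ideals are based. So (b) implies that the steps of every maximal chain of based ideals are exactly the Calogero–Moser left cells.

Part (a) follows from 1.3, 1.4 and 2.3. Indeed, the $d_\eta$ preserve the eigenlines of $M_\infty$, and their joint eigenvalues on these lines are distinct because $E$ is a cyclic module. The other parts are proved in 2.6–2.8.

**2.5** Let $F$ be the full twist, that is, the monodromy along $e^{2\pi i\tau}x$, $0\le\tau\le1$. For $\kappa\notin\mathbb R$ the radial equation is non-resonant, so $F$ is conjugate to $v^B$. Put
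$$I_r=\operatorname{Ker}\prod_{r'\ge r}(F-v^{r'}),$$
where $r'$ runs over eigenvalues of $B$. This is a two-sided ideal and a direct summand, and it is defined over $K$.

**Lemma.** There are a ball $\mathcal U$ about $0\in V$ and maps $X_r(x,\kappa):E_{\ge r}\to E_{<r}$, holomorphic in $x\in\mathcal U$, such that $Y_z(\kappa)I_r$ is the graph of $X_r(x,\kappa)$ for $x\in\mathcal U\cap V^\circ$. One has $X_r(0,\kappa)=0$ and $\|X_r\|\le1$, and $X_r$ converges uniformly as $\kappa\to\infty$. In particular $I_r$ is tilting. All this is locally uniform and holomorphic in $y$.

*Proof.* The graph of $X$ is preserved by $t\partial_t\psi=\kappa(tA+B)\psi$ if its homogeneous components in $x$ satisfy
$$(n/\kappa+\delta)X^{(n)}=(A_{21}+A_{22}X-XA_{11}-XA_{12}X)^{(n)},\qquad\delta X=XB-BX .$$
For the Hilbert–Schmidt norm, $\delta$ is Hermitian and $\delta\ge1$. As $\operatorname{Re}(1/\kappa)\ge0$, we get $\|(n/\kappa+\delta)^{-1}\|\le1$. So the series $\sum_{n\ge1}X^{(n)}$ is majorized by the small solution of $\xi=\|A\|(1+\xi)^2$, and each of its terms converges as $\kappa\to\infty$.

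The monodromy in $t$ on the graph has the eigenvalues $v^{r'}$, $r'\ge r$. So the graph equals $Y_z(\kappa)I_r$ for $\kappa\notin\mathbb R$, and then for all $\kappa$ by continuity. $\square$

**2.6** *Proof* of Theorem (b).

(i) Let $I$ be based. Its index set depends only on $\bar x$. By Remark 1.4, it extends to a locally constant subset of $\varpi^{-1}(\bar x)$ over the complement of the analytic set where two eigenvalues of $M_\infty$ collide. A small ball about $p$ remains connected after a proper analytic subset is removed. So the index set contains all of $\Gamma_p$ or none of it.

(ii) Fix $r$ and put $\mathcal N=I_r/I_{r+1}$. Identify $Y_zI_r/Y_zI_{r+1}$ with $E_r$ by sending $\psi$ to the $E_r$-component of $\psi-X_{r+1}\psi_{>r}$. We get realizations $Y^{\mathcal N}_z$ of $\mathcal N$. Their radial equation is
$$t\partial_tY^{\mathcal N}=\kappa\big(r+A^{\mathcal N}(tx,\kappa)\big)Y^{\mathcal N},$$
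where $A^{\mathcal N}$ is bounded, holomorphic on $\mathcal U$, and zero at the origin. Therefore
$$\hat Y_{t,z}:=t^{-\kappa r}Y^{\mathcal N}_{(tx,y)}=G(tx,\kappa)\,\hat Y_{0,z}\tag{2.6.1}$$
extends to $t=0$. Here $G(\cdot,\kappa)$ is holomorphic and invertible on $\mathcal U$, and $G(0,\kappa)=1$.

The $\hat Y_{t,z}$ form a family of realizations, including $t=0$. Indeed, the required bounds and convergence hold on a circle $|t|=\epsilon$, and hence inside it by the maximum principle. Letting $t\to0$ in (2.3.1) gives the KZ equation
$$d\hat Y_{0,z}=\kappa\,\Omega\,\hat Y_{0,z}.\tag{2.6.2}$$

(iii) Step (d) of 2.3 applies to (2.6.2). So at $t=0$ the operator $\hat M_\infty$ preserves each $E^p\subset E_r$. Near a general point $z$, its eigenvalues $\lambda$ on $E^p$ satisfy $d_y\log\lambda=\langle p,dy\rangle$. Thus eigenvalues that belong to different $p$ have nonconstant ratio.

It follows that for $y$ in a dense open set there is $x_0\in V^\circ$ at which all the decompositions
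$$E_r=E'\oplus E'',\qquad E'=E^p,\qquad E''=\bigoplus_{p'\ne p,\ r(p')=r}E^{p'},$$
are separated. Fix such $y$ and $x_0$, and fix $p$. Let $N\subset\mathcal N$ be the tilting summand with limit $E^p$.

(iv) Let us check that $N$ is a left submodule. In the variable $x$, (2.6.2) is the KZ system of the left $W$-module $E_r$. The KZ systems of the irreducible $W$-modules are irreducible and pairwise non-isomorphic for $\kappa=0$, hence for $\kappa$ outside a discrete set. For such $\kappa$, the map $\hat Y_{0,z}$ identifies Hecke submodules of $\mathcal N_v$ with $W$-submodules of $E_r$.

So $\hat M(\kappa)$ takes $W$-submodules to $W$-submodules, and by continuity this holds for all $\kappa$. That is, the maps (1.2.1) preserve $\operatorname{Hom}_W(E',E'')$. By Remark 1.2, for $\operatorname{Re}\kappa>c$ the subspace $N_0(\kappa)=\hat Y_{0,z}N$ is a $W$-submodule isomorphic to $E^p$. Hence $N$ is a Hecke submodule, and $N_0(\kappa)$ does not depend on $x$.

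The trace of a braid on $N_v$ and its trace on the KZ system of $E^p$ are entire functions of $\kappa$, and they agree for $\operatorname{Re}\kappa>c$. Putting $\kappa=0$, we see that $N$ specializes to $E^p$.

(v) It remains to see that $N$ is tilting for all small $x$. By (2.6.1), $Y_z^{\mathcal N}N=G(x,\kappa)N_0(\kappa)$. For each $\kappa$ with $\operatorname{Re}\kappa>c$, near $x=0$ this is the graph of a series $\sum_nX^{(n)}(x,\kappa)$, where $X^{(n)}:E'\to E''$ is a homogeneous polynomial of degree $n$ in $x$.

By 1.4(a), the same subspace is the graph of a map of norm at most $1$, which converges as $\kappa\to\infty$, whenever $x=tx_1$ with $|t|\le\epsilon$ and $x_1$ in a small ball about $x_0$. By Cauchy's formula, $X^{(n)}$ is bounded by $\epsilon^{-n}$ on this ball, and it converges there. Being a polynomial of degree $n$, it is then bounded by $C^n$ on the unit ball of $V$, and it converges there too.

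So the series converges on a ball independent of $\kappa$, and it has a uniform limit as $\kappa\to\infty$. Thus the preimage $I\subset I_r$ of $N$ is tilting for all small $x\in V^\circ$, and it is based by 1.3. The limit of $Y_zI$ extends continuously to $x=0$, where it equals $E_{>r}\oplus E^p$. Hence the indices of $I$ are as stated. The same reasoning applies to $I_{r+1}$, by 2.5. $\square$

**2.7** *Proof* of Theorem (c). Let $z=(x,y)$ be generic. An automorphism $\sigma$ of $\mathbb C$ over $K$ acts on the local system $\mathcal H$, fixing $v$ and all paths. For $0<|\theta|<\pi/2$ and $t\in\mathbb C^\times$ put
$$f(t)=\sup_{h\ne0}\big(\nu^\theta_{(tx,y)}(\sigma h)-\nu^\theta_{(tx,y)}(h)\big).$$
This function is finite by (1.1.1) and continuous by (1.4.1). It is single-valued because $\sigma$ commutes with the monodromy. We show that $f\le0$ for all but countably many $\theta$.

(i) *The function $f$ is subharmonic.* Suppose that on a disc the formula (1.3.1) holds with one fixed basis $C_k$ and with holomorphic $S_k(t)$. On this disc
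$$f=\max_k\big(\nu^\theta(\sigma C_k)-\operatorname{Re}\,e^{i\theta}S_k\big)$$
is a maximum of finitely many harmonic functions. Such a disc exists about any generic $t$, by 1.4(a). By 1.4(b) and continuity, it also exists about any $t$ at which the numbers $\operatorname{Re}\,e^{i\theta}(S_k+2\pi in)$ are distinct.

Since $t=1$ is generic, the eigenvalues collide only on a discrete set, and the non-generic $t$ form a countable union of analytic arcs and points. After excluding countably many $\theta$, no two of the above numbers agree identically on any of these arcs. Then $f$ is subharmonic outside a closed countable set. Being continuous, it is subharmonic everywhere.

(ii) *An estimate.* Let $h_k$ be a basis fixed by $\sigma$. Suppose that, for large $\kappa$ with argument $\theta$,
$$\|Yh_k\|\le e^{|\kappa|(b_k+\epsilon)},\qquad|\det(Yh_k)|\ge e^{|\kappa|(\sum b_k-\epsilon)} .$$
By Cramer's rule, $\nu^\theta(\sum a_{k,n}v^nh_k)$ is within $|W|\epsilon$ of $\max_{a_{k,n}\ne0}(b_k-2\pi n\sin\theta)$. This maximum is $\sigma$-invariant, so $f\le2|W|\epsilon$.

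(iii) *Near $0$.* Take a basis $h_k\in I_{r_k}$ defined over $K$ and adapted to the filtration by the $I_r$. On the graph of $X_r$, the radial equation for the component in $E_{\ge r}$ has matrix $\kappa(B+O(t))$. Hence $\|Yh_k\|\le e^{C|\kappa|}|t|^{r_k\operatorname{Re}\kappa}$ for small $t$ of bounded argument. Also $|\det Y|\ge e^{-C|\kappa|}$, and $\sum r_k=\operatorname{tr}B=0$. By (ii), $f$ is bounded above near $0$.

(iv) *Near $\infty$.* Along all but finitely many rays we can take $h_k$ to be the paths $\gamma_w$. Then (2.2.1) and (2.2.2) give the assumption of (ii) with $\epsilon=O(1/|t|)$. In all directions $f\le C|t|$, by (2.3.1). By Phragmén–Lindelöf, $f$ is bounded above near $\infty$.

So $f$ is constant, and (iv) shows that $f\le0$. In particular $\nu^\theta_z(\sigma C_k)\le\operatorname{Re}\,e^{i\theta}S_k$ for a dense set of $\theta$ in $(-\pi/2,\pi/2)$. By (1.3.1), every exponent that occurs in $\sigma C_k$ differs from $S_k$ by a real number. As $z$ is generic, $\sigma C_k\in\mathbb CC_k$. Scale $C_k$ so that one of its coefficients in a basis $v^n\gamma_w$ equals $1$. Then it is fixed by every $\sigma$. $\square$

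**2.8** *Proof* of Theorem (d). Let $\mathcal C\subset V_{\mathbb R}$ be a chamber, and let $x\in\mathcal C$. The image of $\mathcal C$ in $V^\circ/W$ is contractible and contains the image of $-y^*$. So $\mathcal H_z$ is canonically the Iwahori–Hecke algebra. Its standard basis $T_u$ consists of the paths from the real chambers to $\mathcal C$ through the tube $V_{\mathbb R}-i\mathcal C$. The complex conjugate paths form the costandard basis $\bar T_u=T_{u^{-1}}^{-1}$. The Kazhdan–Lusztig basis [L, Theorem 5.2] satisfies
$$c_u=\sum p_{u',u}(v)\,T_{u'}=\sum p_{u',u}(v^{-1})\,\bar T_{u'},\qquad p_{u',u}\in\delta_{u',u}+v^{-1}\mathbb Z[v^{-1}].\tag{2.8.1}$$
Let $\mathcal K$ be the $\mathbb C$-span of the $c_u$. We write a dot for the symmetric bilinear forms on $\mathcal K$ and $E$ in which the $c_u$ and the $e_w$ are orthonormal.

(i) For $\kappa\in-i\mathbb R_{>0}$, the paths $\gamma_w$ at $\kappa x$ are the $T_u$, for a bijection $u=u(w)$. For $\kappa\in i\mathbb R_{>0}$ they are the corresponding $\bar T_u$. In both cases the radial equation is skew-Hermitian, so the vectors $\psi_w$ are orthonormal. Replacing $\kappa$ by $-\kappa$ conjugates them.

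By (2.8.1), the vectors $Y_z(\kappa)c_u$ therefore become orthonormal as $\kappa\to\pm i\infty$, and
$$Y_z(\kappa)h\cdot Y_z(-\kappa)h'\longrightarrow h\cdot h'\qquad(h,h'\in\mathcal K).\tag{2.8.2}$$
The matrices $D$ are symmetric, so the left side does not change when $x$ moves into the complex domain.

(ii) Let $\mathcal V$ be the connected open set of points $x+i\eta$, where $x\in\mathcal C$, $\eta\in V_{\mathbb R}$ and $|\eta|<\epsilon\min(1,\operatorname{dist}(x,\partial\mathcal C))$. For small $\epsilon$, transport from $x$ to $x+i\eta$ by (2.3.1) changes norms by a factor of at most $e^{|\kappa|}$.

At a generic point of $\mathcal V$, normalize the tilting basis so that $|\operatorname{Im}S_k|\le\pi$. By (i), the coefficients of $C_k$ in the basis $c_u$ grow at most like $e^{(\pi+1+o(1))|\kappa|}$ on the imaginary axis. Since $\pi+1<2\pi$, they are constants. So the $C_k$ form a basis of $\mathcal K$.

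For $k\ne l$ we have $\operatorname{Im}S_k\ne\operatorname{Im}S_l$. So for $h=C_k$ and $h'=C_l$, the left side of (2.8.2) tends to $0$ at one end of the imaginary axis. Thus the $C_k$ are orthogonal.

Two orthogonal bases that differ by a triangular matrix are proportional. By 1.4(b), the tilting basis is therefore the same at all generic points near any point of $\mathcal V$ with distinct eigenvalues. Such points form a connected set, so there is only one tilting basis on $\mathcal V$.

(iii) We compute this basis at a generic point $tx+i\eta$ with $t$ large. Here $x$ is fixed, and $\eta$ is close to a fixed small vector for which the numbers $\langle\eta,wy\rangle$ are distinct and less than $\pi$ in absolute value. By (2.2.1) and (2.8.1), on both halves of the imaginary axis
$$\|Y(\kappa)c_{u(w)}\|\le C\exp\big(-\operatorname{Im}\kappa\,\langle\eta,wy\rangle+C|\kappa|/t\big).$$
By (1.3.1), each $C_k$ that occurs in $c_{u(w)}$ satisfies $|\operatorname{Im}S_k-\langle\eta,wy\rangle|\le C/t$. For large $t$ these conditions are mutually exclusive for different $w$. So each $c_u$ involves exactly one $C_k$. $\square$

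**2.9 Remarks.** (i) If all $m_{H,j}$ vanish, then $Y(\kappa)=e^{\kappa A}$, and the tilting basis of the group algebra is $W$ itself. In general the basis does depend on the base point: moving $x$ around a loop multiplies it by the corresponding braid. For real groups, 2.8 provides a preferred choice.

(ii) At a single small generic $x$, Theorem (b) shows that the left cells of the basis, defined by its structure constants in the usual way, are contained in the Calogero–Moser cells. Such a cell is all of $\Gamma_p$ whenever $E^p$ is irreducible. The exact statement in (b) uses all small $x$ at once, and I have not proved that one $x$ always suffices.

(iii) I have not proved that the basis can be scaled to a basis over $\mathcal O_K[v,v^{-1}]$, nor any positivity property.
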